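\documentclass{amsart}

\title[On the homotopy type of $K$-theory when $p$ is nilpotent]{On the homotopy type of the algebraic $K$-theory of rings in which $p$ is nilpotent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
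\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sma}{\wedge}
\newcommand{\wh}{\widehat}
\newcommand{\TC}{\textnormal{TC}}
\newcommand{\TP}{\textnormal{TP}}
\newcommand{\hur}{\textnormal{hur}}

\begin{document}

\begin{abstract}
Let $R$ be a commutative ring in which the prime $p$ is nilpotent, such as $\bZ/p^n$. We show that the distance from $K(R)$ to an Eilenberg--Mac Lane spectrum is governed by one elementary number, the largest $\nu$ for which $R$ maps to a $p$-adic valuation ring modulo $p^\nu$. We find the exact growth rate of the denominators needed to split the Postnikov tower of $K(R)$, and prove that $K(R)$ is $H\bZ$-nilpotent if and only if $\nu<p/(p-1)$. We also determine which permutation representations of $p$-groups $K(R)$ detects rationally, and show that the $K$-groups of every finite commutative ring with $\nu>p/(p-1)$ have exponentially growing exponents.
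\end{abstract}

\maketitle

\section{Introduction}
Fix a prime $p$, and write $K(R)$ for the connective algebraic $K$-theory spectrum of $R$, localized at $p$. If $p=0$ in $R$ then $K(R)$ is a module over $K(\bF_p)\simeq H\bZ_{(p)}$ \cite{Qu72}, so it is a wedge of Eilenberg--Mac Lane spectra. At the other extreme, the $K$-theory of the Witt vectors $W(k)$ of a perfect field of characteristic $p$ has chromatic height one.

The rings $W_n(k)$ with $n\geq 2$ lie in between, and the known facts point both ways. Angeltveit \cite{An11} showed that $K(W_n(k))$ detects $\alpha_1\in\pi_{2p-3}(\bS)$, so it is not a wedge of Eilenberg--Mac Lane spectra. Bhatt, Clausen and Mathew \cite{BCM20} showed that it is nevertheless $K(1)$-acyclic. In this paper we measure where between the two extremes it lies, and we do so for every commutative ring in which $p$ is nilpotent.

By a \emph{$p$-adic valuation ring} we mean the ring of integers $V$ in a complete algebraically closed extension of $\bQ_p$, with real valuation $v$ normalized by $v(p)=1$. Let $R$ be a nonzero commutative ring in which $p$ is nilpotent. Its \emph{precision} is
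\[
 \nu(R)=\sup\{v(\pi) \mid \textnormal{there is a ring map } R\to V/\pi\},
\]
where $V$ runs over all $p$-adic valuation rings. Let $\rho(R)$ be the unique positive number with
\begin{equation}\label{eq:rho}
 \sum_{s\geq 0}\min\Big(1,\frac{1}{p^s\rho(R)}\Big)=\nu(R).
\end{equation}
For $R=W_n(k)$ we have $\nu=n$ and $\rho=p^{2-n}/(p-1)$.

Let $e_m(R)$ be the least $e\geq 0$ such that $p^e$ times the unit map $\bS\to\tau_{\leq m}K(R)$ extends over $\bS\to H\bZ$. This is the denominator needed to treat $K(R)$ as an $H\bZ$-module through degree $m$. For every associative $R$-algebra $B$, the number $p^{e_m(R)}$ kills the $k$-invariant which attaches $K_m(B)$, and it kills the kernel of the $p$-local Hurewicz map $K_m(B)\to H_m(GL(B))$ (Lemma \ref{l:hurewicz}).

\begin{lettertheorem}\label{t:mainrate}
Suppose $R$ is a nonzero commutative ring in which $p$ is nilpotent. Then
\[
 \lim_{m\to\infty}\frac{e_m(R)}{m}=\frac{\max(0,\,1-\rho(R))}{2p-2}.
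\]
Moreover, the following are equivalent.
\begin{enumerate}
\item $\nu(R)<p/(p-1)$.
\item Some nonzero multiple of the unit $\bS\to K(R)$ extends over $H\bZ$.
\item $K(R)$ is $H\bZ$-nilpotent, that is, it can be built from $H\bZ$-modules using finitely many cofiber sequences and retracts.
\end{enumerate}
\end{lettertheorem}

For $W_n(k)$ with $n\geq 2$ the limit is
\[
 \frac{1}{2p-2}\Big(1-\frac{1}{(p-1)p^{n-2}}\Big).
\]
These numbers interpolate between $0$, the rate for $H\bZ$, and $1/(2p-2)$, the rate for $ku$ and for the sphere. None of these spectra $K(W_n(k))$ is $H\bZ$-nilpotent, so no connective cover of one is a wedge of Eilenberg--Mac Lane spectra.

Behind this is a character theory. A virtual finite $G$-set $X$ gives a virtual representation $R[X]$, and hence a class in $K(R)^0(BG)$. Over a field of characteristic $p$, and for a $p$-group $G$, this class remembers only the rank. Over $W_n(k)$ it remembers more.

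\begin{lettertheorem}\label{t:mainchar}
Suppose $R$ is a nonzero commutative ring in which $p$ is nilpotent, and let $r=\lfloor\nu(R)-\frac{1}{p-1}\rfloor$. Let $X$ be a virtual finite $G$-set for a finite $p$-group $G$. Then $R[X]$ has finite order in $K(R)^0(BG)$ if and only if $|X^g|=0$ for all $g\in G$ with $g^{p^r}=1$.
\end{lettertheorem}

So $K(W_n(k))$ sees the character of $X$ on exactly the elements of order less than $p^n$. The threshold in Theorem \ref{t:mainrate} also shows up in the $K$-groups.

\begin{lettertheorem}\label{t:mainexp}
Suppose $R$ is a finite commutative ring of $p$-power order with $\nu(R)>p/(p-1)$. Then
\[
 \omega(R)=\nu(R)-1-\frac{2-\rho(R)}{p-1}
\]
is positive, and the $p$-group $K_{2i-1}(R)$ contains an element of order at least $p^{\omega(R)i-o(i)}$ as $i\to\infty$.
\end{lettertheorem}

In contrast, the exponent of $K_{2i-1}(\bF_q[x]/(x^n),(x))$ grows only linearly in $i$ \cite{HeMa97b}.

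\begin{remark}
We do not determine the decomposition of $K_{2i-1}(W_n(k))$ into cyclic groups. Theorem \ref{t:mainexp} is a lower bound; we do not claim that $\omega(R)$ is optimal, and we do not prove a converse. Theorems \ref{t:mainrate} and \ref{t:mainchar} need no finiteness or regularity hypotheses, and all three theorems include $p=2$.
\end{remark}

\subsection{Main proof ideas}
The $K(1)$-acyclicity of $K(R)$ says that the Bott element $\beta$ is nilpotent mod $p$ in any commutative algebra over both $ku$ and $K(R)$. We ask how divisible by $p$ it is. The answer is that $\beta^{p-1}$ behaves like a multiple of $p^{\rho(R)}$, as long as $\rho(R)\leq 1$.

For the upper bounds we build $K(R)$ in finitely many steps from modules over $ku$-algebras in which this divisibility holds, up to an arbitrarily small loss (Theorem \ref{t:small}). These algebras come from $\TC^-$ of a semiperfectoid cover of $R$. We cannot compute their homotopy rings, but divisibility can be tested on valuations. The key observation is that a valuation on such a homotopy ring determines a new untilt, and with it a map from $R$ to a truncated valuation ring. A valuation at which $\beta$ is not very divisible produces a map of high precision, and Equation \ref{eq:rho} is the rate of exchange. Stunted lens spaces and the Kahn--Priddy map then turn divisibility of $\beta$ into a bound on $e_m(R)$.

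For the lower bounds we map $R$ to $V/\pi$ and study $\TP_0(V/\pi)$ using Gauss valuations. Theorem \ref{t:mainchar} needs a finer argument at the boundary of the range of these valuations. For Theorem \ref{t:mainexp} we use cyclic homology to find a class of large order in the homology of $K(R)$, and move it to homotopy using Theorem \ref{t:mainrate}.

\subsection{Relations to previous work}
Antieau, Krause and Nikolaus \cite{AKN24} gave an algorithm for the $K$-groups of finite chain rings, proved that the even groups vanish in large degrees, and found the nilpotence degree of $v_1$ in the mod $p$ syntomic cohomology of $\bZ/p^n$. Hahn, Levy and Senger \cite{HLS24} computed $K(\bZ/p^n)$ modulo $(p,v_1^j)$ for $j<p^{n-2}$ and $p$ odd, and Krause and Senger \cite{KS24} found the exact range of even vanishing. The results on $v_1$ in \cite{BCM20,AKN24,HLS24} are the closest to ours. They concern a fixed power of $p$, while the phenomena here involve all powers at once: each $K(R)/p^e$ is $H\bZ$-nilpotent.

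Universal bounds on $k$-invariants are due to Arlettaz \cite{Ar88} and Mathew \cite{Ma16}. The $q$-de Rham complexes of $\bZ/p^n$ were studied from an analytic point of view, in the limit $n\to\infty$, by Meyer and Wagner \cite{MW24}. The threshold $r+\frac{1}{p-1}$ in Theorem \ref{t:mainchar} is the number in Fontaine's ramification bound \cite{Fo85}, whose proof also uses points modulo $p^\nu$. Our descent through relative $THH$ follows \cite{BMS19,KN22,LW22}, and the cofiber sequence in Section \ref{s:exponent} is due to Antieau, Mathew, Morrow and Nikolaus \cite{AMMN22}.

\subsection{Conventions}
All spectra, including $\bS$, $H\bZ$ and $ku$, are $p$-local, and $\TC$, $\TC^-$ and $\TP$ are $p$-completed. Throughout, $R$ is a nonzero commutative ring in which $p$ is nilpotent. The symbol $\doteq$ denotes equality up to a unit, and $\Phi_n$ is the $n$'th cyclotomic polynomial. For a ring spectrum $E$, a spectrum is \emph{$E$-nilpotent} if it lies in the thick ideal generated by $E$ \cite{Bo79}. A thick ideal which contains a ring spectrum contains all modules over it, and we use this without comment.

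\section{The precision of a ring}
In this section we collect the elementary facts we need about $\nu$ and $\rho$. If $p^N=0$ in $R$ then $1\leq\nu(R)\leq N$, since $R$ maps to a perfect field $k=W(k)/p$. A map $R\to R'$ gives $\nu(R')\leq\nu(R)$. The number $\rho$ is a continuous, strictly decreasing function of $\nu$, and for an integer $s\geq 1$ we have
\begin{equation}\label{eq:breaks}
 \nu=s+\tfrac{1}{p-1}\quad\Longleftrightarrow\quad\rho=p^{1-s}.
\end{equation}

\begin{example}
Let $\cO$ be the ring of integers in a $p$-adic field with uniformizer $\varpi$ and ramification index $e$. Under a map to $V/\pi$ with $v(\pi)>1$, the element $\varpi$ must acquire valuation $1/e$. Hence $\nu(\cO/\varpi^n)=\max(1,n/e)$, and Theorem \ref{t:mainrate} says that $K(\cO/\varpi^n)$ is $H\bZ$-nilpotent exactly when $n<ep/(p-1)$.
\end{example}

\begin{lemma}\label{l:attained}
The supremum defining $\nu(R)$ is attained, and $\nu(R)$ is the infimum of $\nu(R')$ over the finitely generated subrings $R'\subset R$.
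\end{lemma}

\begin{proof}
Let $\nu'\geq\nu(R)$ be this infimum. For each pair $(R',j)$ with $j\geq 2$, choose a map $R'\to V_{R',j}/\pi_{R',j}$ with $\nu'-1/j\leq v(\pi_{R',j})\leq\nu'$. The pairs form a directed set. Choose an ultrafilter containing the set of upper bounds of each pair. The ultraproduct is a valuation ring $V^*$ with an element $\pi^*$ and a ring map $R\to V^*/\pi^*$. The limit of the valuations is a valuation $V^*\to[0,\infty]$ taking the value $1$ on $p$ and $\nu'$ on $\pi^*$. It is induced by a map from $V^*$ to a $p$-adic valuation ring, and both claims follow.
\end{proof}

Given $\nu$ and the corresponding $\rho$, define
\[
 \psi(x)=\nu x-\sum_{s\geq 1}\min(x,p^{-s}),\qquad x>0.
\]
This function is convex. By Equation \ref{eq:rho} it is negative for $x<\rho/p$, zero at $\rho/p$, and positive for $x>\rho/p$. Reindexing the sum gives $\psi(px)=p\psi(x)+\min(1,px)$.

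\begin{lemma}\label{l:convex}
Suppose $x\geq\rho/p$ and $w\geq\max(0,\min(1,x)-\psi(x))$. If $\rho\leq 1$ then $x+(p-1)w\geq\rho$. If $\rho>1$ then $x+(p-1)w\geq 1+\epsilon/p$, where $\epsilon=p-(p-1)\nu>0$.
\end{lemma}

\begin{proof}
Suppose $\rho\leq 1$. We may assume $x\leq\rho$, and then $x+(p-1)w\geq px-(p-1)\psi(x)$. The right hand side is concave. Since $\psi(\rho/p)=0$ and $\psi(\rho)=\rho$, it equals $\rho$ at both ends of $[\rho/p,\rho]$.

Suppose $\rho>1$. Then $x>1/p$, so $\psi(x)=\nu x-\frac{1}{p-1}$. If $x\leq 1$ we get $x+(p-1)w\geq 1+\epsilon x$. If $x\geq 1$ we use $w\geq(1-\psi(x))/p$ and get $x+(p-1)w\geq 1+\epsilon x/p$.
\end{proof}

\begin{lemma}\label{l:integral}
Let $B$ be a commutative ring and let $y\in B$ be nilpotent mod $p$. Suppose $v(h(y))\geq\theta'$ for every ring map $h$ from $B$ to a $p$-adic valuation ring. If $0<\theta<\theta'$ then $y^a\in p^bB$ for some positive integers $a,b$ with $b/a\geq\theta$.
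\end{lemma}

\begin{proof}
Choose $a_0,b_0$ with $\theta<b_0/a_0<\theta'$. We claim that $y^{a_0}\in p^{b_0}\cV$ for every map from $B$ to an arbitrary valuation ring $\cV$. This is clear if $p$ is zero or a unit in $\cV$. Otherwise the localization of $\cV/\bigcap_n p^n\cV$ at the radical of $(p)$ has rank one, so $\cV$ maps to a $p$-adic valuation ring. If the claim failed then $y^{a_0}$ would divide $p^{b_0}$ in $\cV$, contradicting the hypothesis.

By the valuative criterion \cite[Proposition 1.1.5 and Theorem 6.8.3]{HuSw06}, $y^{a_0}$ is integral over the ideal $(p^{b_0})$. An equation of integral dependence of degree $N$ gives $y^{a_0j}\in p^{b_0(j-N+1)}B$ for all $j\geq N$. Now take $j$ large.
\end{proof}

\section{The trace method}
In this section we state the known results on perfectoid rings that we use.

\subsection{Perfectoid rings and their quotients}\label{ss:perfectoid}
Let $Q$ be a perfectoid ring, let $A=W(Q^\flat)$ with Frobenius $\varphi$, and let $\xi$ generate the kernel of $A\to Q$. By \cite[Section 6]{BMS19},
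\[
 \TC^-_*(Q)=A[u,t]/(ut-\xi),\qquad |u|=2,\quad |t|=-2.
\]
Call $f\in Q$ \emph{admissible} if it is a nonzerodivisor and $S=Q/f$ has bounded $p$-power torsion. Then $S$ is quasiregular semiperfectoid. Its prismatic cohomology $\Delta_S$ is an $A$-algebra with a Nygaard filtration $\cN^m\Delta_S$, normalized so that $A\to\Delta_S/\cN^1\Delta_S=S$ is the quotient map. Let $\wh{\Delta}_S$ be the completion for this filtration. By \cite[Theorem 7.2]{BMS19} and \cite[Theorem 13.1]{BS22},
\[
 \TP_*(S)=\wh{\Delta}_S[t^{\pm 1}],\qquad \TC^-_{2m}(S)=\cN^m\wh{\Delta}_S\cdot t^{-m}.
\]
Suppose $Q\to Q'$ is a map of perfectoid rings and $f$ is admissible in both. Then, with derived tensor product and completion,
\begin{equation}\label{eq:basechange}
 \cN^m\Delta_{Q'/f}\simeq\big(\cN^m\Delta_{Q/f}\otimes_AW(Q'^\flat)\big)^\wedge_{(p,\xi)}.
\end{equation}
Indeed, prismatic cohomology and its conjugate filtration commute with base change, and the Nygaard quotients are the stages of the conjugate filtration \cite[Theorem 12.2]{BS22}.

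\begin{prop}\label{p:envelope}
Let $V$ be a $p$-adic valuation ring, $A=W(V^\flat)$, and $\pi=Y^\sharp$ with $0\neq Y\in V^\flat$. Put $d_m=\prod_{s\geq 1}\varphi^s(\xi)^{\lfloor m/p^s\rfloor}$.
\begin{enumerate}
\item There are elements $\gamma_m\in\cN^m\Delta_{V/\pi}$ with $d_m\gamma_m=[Y]^m$, and $\cN^m\Delta_{V/\pi}$ is generated as a $(p,\xi)$-complete $A$-module by the $\xi^{\max(m-j,0)}\gamma_j$, $j\geq 0$.
\item Every element of $\wh{\Delta}_{V/\pi}$ has the form $\sum_{m\geq 0}a_m\gamma_m$ with $a_m\in A$.
\item Suppose $\cO$ is a $(p,\xi)$-complete $A$-algebra and a domain, in which each $d_m$ is nonzero and divides $[Y]^m$. Then there is an $A$-algebra map $\Delta_{V/\pi}\to\cO$.
\end{enumerate}
\end{prop}

\begin{proof}
The universal case is $S=\bZ_p^{cyc}\langle T^{1/p^\infty}\rangle/T$, with $Y=T^\flat$. By \cite[Section 12.2]{BS22}, $\Delta_S$ is the completion of the ring which is free over $W((\bZ_p^{cyc})^\flat)$ on the fractions $[Y]^i/[\lfloor i\rfloor]_q!$ for $i\in\bZ[1/p]_{\geq 0}$. Multiplying these by $\xi^{\max(m-\lfloor i\rfloor,0)}$ gives a topological basis of $\cN^m\Delta_S$. The $q$-factorial $[m]_q!$ is a unit multiple of $d_m$. So (1) and (3) follow from Equation \ref{eq:basechange}. By (1), an element of $\wh{\Delta}_{V/\pi}$ is a sum $\sum_m\sum_{j\leq m}a_{m,j}\xi^{m-j}\gamma_j$. Since $A$ is $\xi$-complete we can sum over $m$ first, which gives (2).
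\end{proof}

\subsection{The Bott element}
By Suslin's theorem $K(\cO_{\bC_p})^\wedge_p\simeq ku^\wedge_p$ as ring spectra; see \cite[Construction 2.8]{BCM20}. The trace sends $\beta$ to a unit multiple of $([\varepsilon^{1/p}]-1)u$, where $\varepsilon=(1,\zeta_p,\zeta_{p^2},\ldots)$ \cite{He06}, \cite[Section 1.3]{HN20}. Since $\xi\doteq([\varepsilon]-1)/([\varepsilon^{1/p}]-1)$, this gives
\begin{equation}\label{eq:v1}
 v_1=\beta^{p-1}\doteq\xi u^{p-1}\pmod p.
\end{equation}
Here $v_1$ is defined mod $p$ in any complex orientable ring spectrum, independently of the orientation. The formula $v_1\doteq\xi u^{p-1}$ then holds in $\TC^-_*(V_0)/p$ for the ring of integers $V_0$ in any perfectoid subfield of $\bC_p$, because the inclusion $V_0^\flat\subset\cO_{\bC_p}^\flat$ of valuation rings reflects divisibility.

\begin{lemma}\label{l:kunilpotent}
The spectrum $K(\bZ_p)^\wedge_p$ is $ku$-nilpotent, and hence so is $\TC(R)$.
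\end{lemma}

\begin{proof}
Let $M=K(\bZ_p)^\wedge_p$. The map $M\to L_{K(1)}M$ is an isomorphism on homotopy in large degrees \cite{BoMa94,Ro99}, and $L_{K(1)}M$ is the fiber of a self-map of $L_{K(1)}(KO\sma M)$ \cite{Bo79}. Take connective covers. It follows that $M$ differs from the fiber of a map between $ko$-modules by finitely many Eilenberg--Mac Lane spectra. The latter are $ku$-modules, and $ko$ is $ku$-nilpotent because $ku\simeq ko\sma C\eta$ and $\eta$ is nilpotent.
\end{proof}

\section{Dividing the Bott element by $p$}
In this section we prove the result on which all our upper bounds rest.

\begin{defn}
Let $0<\theta\leq 1$. A commutative $ku$-algebra $E$ is \emph{$\theta$-small} if there are an element $y\in\pi_{2p-2}E$ and positive integers $a,b$ with
\[
 y\equiv\beta^{p-1}\pmod p,\qquad y^a\in p^b\pi_*E,\qquad b/a\geq\theta.
\]
Let $\cC_\theta$ be the thick subcategory of spectra generated by all modules over $\theta$-small algebras.
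\end{defn}

The subcategory $\cC_\theta$ is a thick ideal. It contains all $H\bZ$-modules, and in particular all rational spectra. So a spectrum lies in $\cC_\theta$ if and only if its $p$-completion does.

\begin{theorem}\label{t:small}
If $0<\theta\leq 1$ and $\theta<\rho(R)$ then $K(R)\in\cC_\theta$.
\end{theorem}

\subsection{A semiperfectoid cover}
Suppose for now that $R=P/J$ with $P=\bZ[T_1^{\pm 1},\ldots,T_d^{\pm 1}]$. Let $\Lambda$ be the free abelian group on $T_0,\ldots,T_d$, let $\Lambda'=\Lambda[1/p]$, and regard $P$ as $\bZ[\Lambda]/(T_0-1-p)$. Put
\[
 Q=\big(P\otimes_{\bZ[\Lambda]}\bZ[\Lambda']\big)^\wedge_p,\qquad S=R\otimes_{\bZ[\Lambda]}\bZ[\Lambda']=Q/JQ.
\]
Then $Q$ is a perfectoid algebra over the perfectoid valuation ring $V_0=\bZ_p[(1+p)^{1/p^\infty}]^\wedge_p$, and we can take $\xi=[T_0^\flat]-1-p$. Every nonzero $f\in P$ is admissible in $Q$, because the derived quotient $Q/f$ is the completion of a free module over the noetherian ring $P/f$.

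Write $\cH(R)=(ku\sma THH(R))^\wedge_p$, with $S^1$ acting trivially on $ku$, and let
\[
 E=\cH(S)^{hS^1}.
\]
This is a commutative algebra over $ku$ and over $\TC^-(S)$.

\begin{lemma}\label{l:descent}
The spectrum $\cH(R)^{hS^1}$ lies in the thick subcategory generated by $E$.
\end{lemma}

\begin{proof}
We have $THH(\bS[\Lambda])=\bS[LB\Lambda]$, and the constant loops give an $S^1$-equivariant extension $B\Lambda\to LB\Lambda\to\Lambda$ with trivial action on the outer terms. Hence
\[
 THH(R)\sma_{\bS[B\Lambda]}\bS\simeq THH(R/\bS[\Lambda]).
\]
The Thom isomorphism gives a cofiber sequence $\Sigma ku\to ku[B\bZ]\to ku$ of $ku[B\bZ]$-modules, in which the outer terms are modules through the augmentation. So $ku[B\Lambda]$ has a finite filtration whose quotients are suspensions of $ku$. By base change, $\cH(R)$ has a finite equivariant filtration whose quotients are suspensions of $(ku\sma THH(R/\bS[\Lambda]))^\wedge_p$.

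Since $\bS[\Lambda]$ is a module retract of $\bS[\Lambda']$, the spectrum $THH(R/\bS[\Lambda])$ is an equivariant retract of
\[
 THH(R/\bS[\Lambda])\sma_{\bS[\Lambda]}\bS[\Lambda']\simeq THH(S/\bS[\Lambda'])\simeq THH(S)\sma_{\bS[B\Lambda']}\bS.
\]
The last spectrum is $p$-adically equivalent to $THH(S)$, because $B\Lambda'$ is acyclic mod $p$. Now take homotopy fixed points.
\end{proof}

\subsection{From valuations to points}

\begin{prop}\label{p:Esmall}
If $0<\theta\leq 1$ and $\theta<\rho(R)$ then $E$ is $\theta$-small.
\end{prop}

\begin{proof}
Let $A=W(Q^\flat)$ and $z=T_0^\flat-1\in Q^\flat$, so that $\xi\equiv[z]$ mod $p$. By Equation \ref{eq:v1} for $V_0$, there is an element $y\doteq[z]u^{p-1}$ with $y\equiv\beta^{p-1}$ mod $p$ in $\pi_*E$.

For some $N$ the ring $E$ is an algebra over $K(\bZ/p^N)$, so it is $K(1)$-acyclic by the main theorem of \cite{BCM20}. Hence $E[\beta^{-1}]/p=0$, and $y$ is nilpotent mod $p$. So is $[z]$, since $[z]^p\doteq yt^{p-1}$ mod $p$.

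We will apply Lemma \ref{l:integral} to the even part of $\pi_*E$. Let $h$ be a map from this ring to a $p$-adic valuation ring $V$, and let $x=v(h[z])$. We have just seen that $x>0$. If $x=\infty$ then $h(y)=0$, so assume $x$ is finite.

By the universal property of Witt vectors, the restriction of $h$ to $A$ factors as
\[
 A=W(Q^\flat)\to W(V^\flat)\to V,
\]
where the first map is induced by a map $Q^\flat\to V^\flat$ and the second, which we also call $h$, is the canonical one. The image of $\xi$ in $W(V^\flat)$ is distinguished, and its reduction mod $p$ has valuation $x$. Therefore
\[
 V'=W(V^\flat)/\xi
\]
is another untilt of $V^\flat$ in characteristic zero. It is a $p$-adic valuation ring, and its normalized valuation satisfies $v'(a^\sharp)=v(h[a])/x$ for $a\in V^\flat$ \cite[Chapitre 2]{FF18}.

We have a map $P\to Q=A/\xi\to V'$. Choose $f\in J$ which generates the nonzero ideal $JV'$. Then $R$ maps to $V'/f$, so $v'(f)\leq\nu=\nu(R)$. Writing $f=Y^\sharp$ in $V'$, we get
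\[
 v(h[Y])\leq\nu x.
\]

The map $\TC^-(Q/f)\to E$ shows that $h$ restricts to an $A$-algebra map $\Delta_{Q/f}\to V$ which takes $\cN^m\Delta_{Q/f}$ into $h(t)^mV$. The $W(V^\flat)$-modules $h(t)^mV$ are $(p,\xi)$-complete. By Equation \ref{eq:basechange}, $h$ therefore extends to a $W(V^\flat)$-algebra map $\Delta_{V'/f}\to V$ with the same property. Applying it to the relation $d_m\gamma_m=[Y]^m$ gives
\[
 m\nu x\geq m\,v(h(t))+\sum_{s\geq 1}\lfloor m/p^s\rfloor\min(1,p^sx),
\]
because $\varphi^s(\xi)\equiv[z]^{p^s}$ mod $p$. Dividing by $m$ and letting $m\to\infty$, we find that
\[
 0\leq v(h(t))\leq\psi(x).
\]
So $x\geq\rho/p$, and $ut=\xi$ gives $v(h(u))\geq\min(1,x)-\psi(x)$. By Lemma \ref{l:convex},
\[
 v(h(y))=x+(p-1)v(h(u))\geq\theta'
\]
for a constant $\theta'>\theta$ which does not depend on $h$. Lemma \ref{l:integral} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:small}]
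By Lemma \ref{l:attained}, some finitely generated subring $R'$ has $\theta<\rho(R')$. Since $K(R)$ is a $K(R')$-module, we may assume that $R$ is finitely generated. The ideal $(p)$ is nilpotent, so after $p$-completion $K(R)$ is the pullback of $\TC(R)\to\TC(R/p)\leftarrow K(R/p)$ \cite{DGM13}. The last two terms are $H\bZ$-modules, so it suffices to treat $\TC(R)$.

For each generator $a$ of $R$, either $a$ or $1-a$ is invertible locally. By Zariski descent, $\TC(R)$ is a finite limit of spectra $\TC(R'')$, where $R''$ is a localization of $R$ which is a quotient of a Laurent polynomial ring. Nonzero localizations have $\rho(R'')\geq\rho(R)$. So we may assume $R=P/J$ as above.

By Lemma \ref{l:descent} and Proposition \ref{p:Esmall}, the ring $\cH(R)^{hS^1}$ lies in $\cC_\theta$. So does its module $(\cH(R)^{tS^1})^\wedge_p$. The $p$-completion of $ku\sma\TC(R)$ is the fiber of a map between these two spectra \cite[Remark 2.4]{AMMN22}. Thus the thick ideal
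\[
 \{M \mid M\sma\TC(R)\in\cC_\theta\}
\]
contains $ku$. By Lemma \ref{l:kunilpotent} it contains $\TC(R)$, and $\TC(R)$ is a retract of $\TC(R)\sma\TC(R)$.
\end{proof}

\section{Spectra built from small algebras}
In this section we draw consequences of membership in $\cC_\theta$. Let $c\in ku^2(BS^1)$ be the Euler class of the standard representation $\bC$, so that its line bundle has class $L=1+\beta c$. If $E$ is $\theta$-small and $s\geq 1$, then in $E^*[[c]]$ we have
\begin{equation}\label{eq:Phi}
 \Phi_{p^s}(L)=pU_s+(yc^{p-1})^{p^{s-1}}
\end{equation}
for a series $U_s$ with constant term $1$. This holds because $\Phi_{p^s}(L)\equiv(L-1)^{(p-1)p^{s-1}}$ mod $p$ and $\Phi_{p^s}(1)=p$.

\subsection{Finite groups}

\begin{prop}\label{p:groups}
Let $r\geq 0$ and $M\in\cC_{p^{-r}}$. Let $G$ be a finite $p$-group, and let $X$ be a virtual $G$-set with $|X^g|=0$ whenever $g^{p^r}=1$. Then $X$ acts as zero on $M^*(BG)\otimes\bQ$.
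\end{prop}

\begin{proof}
The rational Burnside ring is a product of fields, so the spectra $M$ satisfying the conclusion form a thick subcategory. It is therefore enough to show that $X$ has finite order in $E^0(BG)$ when $E$ is $p^{-r}$-small.

The map from the Burnside ring to $ku^0(BG)$ factors through the complex representation ring, and induction corresponds to transfer. By Artin's induction theorem we may assume that $G$ is cyclic of order $p^N$. The hypothesis on the character then says that $X\cdot\prod_{r<s\leq N}\Phi_{p^s}(L)=0$ in the representation ring. For $s>r$, Equation \ref{eq:Phi} shows that $\Phi_{p^s}(L)$ divides
\[
 (pU_s)^a-\big({-(yc^{p-1})^{p^{s-1}}}\big)^a.
\]
This is $p^a$ times a unit, since $bp^{s-1}\geq a$. So a power of $p$ kills $X$.
\end{proof}

\subsection{Lens spaces}

\begin{prop}\label{p:lens}
Let $M\in\cC_\theta$ and let $f:\Sigma^\infty BC_p\to M$ be any map. There is a constant $C$ such that, for all $m\geq 0$, the composite $\Sigma^\infty BC_p\to\tau_{\leq m}M$ has order at most $p^{C+(1-\theta)m/(2p-2)}$.
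\end{prop}

Orders can multiply in a cofiber sequence, so we cannot simply check this on modules. We replace it by a condition which is thick.

\begin{proof}
Only finitely many $\theta$-small algebras are needed to build $M$. We can choose one pair $(a,b)$ with $\theta\leq b/a\leq 1$ which works for all of them. Let $\ell=(p-1)a$. Let $Z$ be the cofiber of $S^1_+\to(S^1/C_p)_+$, and put
\[
 B_j=\Sigma^\infty(S^{j\ell\bC}\sma Z)_{hS^1}.
\]
This is the Thom spectrum of $j\ell\bC$ over $BC_p$ with the bottom cell collapsed. So $B_0=\Sigma^\infty BC_p$, the spectrum $B_j$ is $2j\ell$-connected, and we have maps $B_j\to B_{j+1}$. Consider
\[
 \Theta:\prod_{j\geq 1}F(B_j,M)\to\prod_{j\geq 0}F(B_j,M),\qquad (f_j)_j\mapsto\big(f_{j+1}|_{B_j}-p^{a-b}f_j\big)_j,
\]
where $f_0=0$. We claim that one power of $p$ kills all the homotopy groups of the cofiber of $\Theta$.

This is a thick condition on $M$, so we may check it when $M$ is a module over one of our algebras $E$. The Thom isomorphism identifies each $M^*(B_j)$ with a shift of the $E^*[[c]]$-module $N=M^*(B_0)$. It identifies $\Theta$ with multiplication by $c^\ell-p^{a-b}\sigma$ on $N[[\sigma]]$, for a formal variable $\sigma$. The space $\Sigma Z$ is the cofiber of the $p$'th power map $S^{\bC}\to S^{\bC^{\otimes p}}$, which induces multiplication by $\Phi_p(L)$ on $M^*[[c]]$. Hence $\Phi_p(L)^2N=0$.

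Modulo $\Phi_p(L)$, Equation \ref{eq:Phi} gives $p^a\doteq y^ac^\ell$, so $p^a=p^bwc^\ell$ for some $w\in E^*[[c]]$. It follows that
\[
 p^bw\,(c^\ell-p^{a-b}\sigma)\equiv p^a(1-w\sigma)\pmod{\Phi_p(L)}.
\]
Since $1-w\sigma$ is a unit, $c^\ell-p^{a-b}\sigma$ divides $p^{2a}$ modulo $\Phi_p(L)^2$. So $p^{2a}$ kills its kernel and cokernel on $N[[\sigma]]$, and the claim follows.

For the given $M$ we conclude that $(p^Cf,0,0,\ldots)$ is the image of some $(f_j)_j$ under $\Theta$, for some $C$. Then $p^{C+(a-b)j}f=f_{j+1}|_{B_0}$. For $j=\lfloor m/2\ell\rfloor$, every map $B_{j+1}\to\tau_{\leq m}M$ is null, and $(a-b)j\leq(1-\theta)m/(2p-2)$.
\end{proof}

\subsection{From lens spaces to $H\bZ$}
Let $\kappa:\Sigma^\infty B\Sigma_p\to\bS$ be the Kahn--Priddy map \cite{KP72}. Its source is a retract of $\Sigma^\infty BC_p$. Let $D$ be the cofiber of the zeroth Postnikov section $C\kappa\to H\bZ$ of its cone.

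\begin{lemma}\label{l:KP}
If $M$ is $ku$-nilpotent then one power of $p$ kills all of $M^*(D)$.
\end{lemma}

\begin{proof}
We compute the Margolis homology of mod $p$ cohomology. For both $H\bZ$ and $C\kappa$, the $Q_0$-homology is $\bF_p$ in degree $0$. The $Q_1$-homology of $H\bZ$ is zero, because $Q_1$ acts on its mod $p$ homology as a derivation with $1$ in its image. The reduced $Q_1$-homology of $B\Sigma_p$ is spanned by the class in degree $2p-2$. In $C\kappa$ the suspension of this class is a unit multiple of $Q_1(1)$, since $\kappa$ is detected by $P^1$ (or $Sq^2$) on the bottom cell. So the $Q_1$-homology of $C\kappa$ is zero too.

Hence $H^*(D;\bF_p)$ is free over the exterior algebra on $Q_0$ and $Q_1$. Then $H^*(ku\sma D;\bF_p)$ is free over the Steenrod algebra, and $ku\sma D$ is a wedge of suspensions of $H\bF_p$ \cite{Mar83}. A map from $D$ to a $ku$-module factors through $ku\sma D$, so it is killed by $p$. The conclusion of the lemma is a thick condition on $M$.
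\end{proof}

\begin{lemma}\label{l:hurewicz}
Let $M$ be a connective $K(R)$-module and let $e=e_m(R)$. There is a homomorphism $q:H_m(M)\to\pi_m(M)$ with
\[
 q\circ\hur=p^e,\qquad p\cdot\hur\circ q=p^{e+1},
\]
where $\hur$ is the Hurewicz map. Moreover, $p^e$ kills the $k$-invariant $\tau_{<m}M\to\Sigma^{m+1}H\pi_m(M)$.
\end{lemma}

\begin{proof}
We may replace $M$ by the $\tau_{\leq m}K(R)$-module $\tau_{\leq m}M$. Write $\iota:\bS\to H\bZ$ for the unit. By the definition of $e$ there is a map $\bar q:H\bZ\sma M\to M$ with $\bar q\circ(\iota\sma M)=p^e$. Let $q=\pi_m(\bar q)$. Composing $H\bZ\sma\bar q$ with the two maps
\[
 \iota\sma H\bZ\sma M,\quad H\bZ\sma\iota\sma M:\quad H\bZ\sma M\to H\bZ\sma H\bZ\sma M
\]
gives $(\iota\sma M)\circ\bar q$ and $p^e$, respectively. The difference $\iota\sma H\bZ-H\bZ\sma\iota$ factors through the fiber of the multiplication $H\bZ\sma H\bZ\to H\bZ$. This fiber is a wedge of suspensions of $H\bF_p$, which proves the second formula.

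Finally, $H\bZ\sma M$ splits as a wedge of Eilenberg--Mac Lane spectra. So $q$ gives a map $M\to\Sigma^mH\pi_m(M)$ which induces $p^e$ on $\pi_m$, and this implies the last claim.
\end{proof}

\section{Truncated valuation rings}
In this section we prove the lower bounds, and then Theorems \ref{t:mainchar} and \ref{t:mainrate}.

\subsection{Gauss valuations}\label{ss:gauss}
Let $V$ be a $p$-adic valuation ring, and let $\pi=Y^\sharp$ have valuation $\nu\geq 1$. Define $\rho$ and $\psi$ using this $\nu$. Put $A=W(V^\flat)$ and $\wh{\Delta}=\wh{\Delta}_{V/\pi}=\TP_0(V/\pi)$, and take $\xi=p-[z]$ with $z^\sharp=p$. We have ring maps $ku\to K(V/\pi)^\wedge_p\to\TP(V/\pi)$. The element $\mu=\beta t$ comes from $A$, and by Equation \ref{eq:v1} it satisfies
\begin{equation}\label{eq:mu}
 \mu^{p-1}\doteq[z]^p\pmod{pA}.
\end{equation}

For $x>0$ the formula
\[
 v_x\Big(\sum_jp^j[a_j]\Big)=\min_j\big(j+x\,v(a_j^\sharp)\big)
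\]
defines a valuation on $A$ \cite[Section 1.4]{FF18}. On a fixed nonzero element it is a concave function of $x$. Let $\cO_x$ be the valuation ring of the completed fraction field. We have $v_x(\varphi^s(\xi))=\min(1,p^sx)$, and therefore
\[
 v_x([Y]^m/d_m)=m\nu x-\sum_{s\geq 1}\lfloor m/p^s\rfloor\min(1,p^sx)\geq m\psi(x).
\]
Suppose $x>\rho/p$, so that $\psi(x)>0$. Proposition \ref{p:envelope} gives a map $\Delta_{V/\pi}\to\cO_x$, which takes $\cN^m$ to elements of valuation at least $m\min(1,x,\psi(x))$. So it extends to a continuous $A$-algebra map
\begin{equation}\label{eq:gauss}
 \wh{\Delta}\to\cO_x.
\end{equation}

\subsection{The boundary}
Suppose that $\nu=s+\frac{1}{p-1}$ for an integer $s\geq 1$, so that $\rho/p=p^{-s}$. The element $w=[z]^{p^s}/p$ has positive valuation under all the maps in Equation \ref{eq:gauss}. Even so, its powers are unbounded.

\begin{lemma}\label{l:boundary}
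There is no $C\geq 0$ such that $p^Cw^N$ lies in the image of $\wh{\Delta}\to\wh{\Delta}[1/p]$ for all $N$.
\end{lemma}

\begin{proof}
Let $x_0=p^{-s}$, and fix $\delta>0$ so that $I=[x_0-\delta,x_0+2\delta]$ is contained in $(p^{-s-1},p^{-s+1})$. For $j\neq s$ the function $v_x(\varphi^j(\xi))$ is linear on $I$. The remaining factor is $\varphi^s(\xi)=p(1-w)$, with $v_x(1-w)=\min(0,p^s(x-x_0))$. So, regarding $\gamma_m$ as the fraction $[Y]^m/d_m$, for $x\in I$ we have
\[
 v_x\big((1-w)^{\lfloor m/p^s\rfloor}\gamma_m\big)=\alpha(m)+\lambda(m)(x-x_0),
\]
where, with $\{\cdot\}$ denoting the fractional part,
\[
 \alpha(m)=\sum_{j\geq 1}\{m/p^j\}\min(1,p^{j-s}),\qquad
 \lambda(m)=\frac{pm}{p-1}+\sum_{1\leq j<s}p^j\{m/p^j\}.
\]
In particular $\alpha(m)\geq 0$ and $0\leq\lambda(m)-\frac{pm}{p-1}\leq p^s$.

Suppose $C$ exists, and choose $H$ with $(H-2p^s)\delta>C$. Given $N$, put $\lambda_0=p^sN$, so that $v_x(p^Cw^N)=C+\lambda_0(x-x_0)$. Call $m$ \emph{low} if $\lambda(m)\leq\lambda_0-H$, \emph{high} if $\lambda(m)\geq\lambda_0+H$, and \emph{middle} otherwise.

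The middle indices are within $H+p^s$ of $(p-1)p^{s-1}N$. Let $H'=2H+4p^s$. For any large $n$ we can choose $N$ so that all middle indices lie in $[p^n-H',p^n-1]$. They then satisfy $\{m/p^j\}\geq 1/2$ whenever $2H'\leq p^j\leq p^n$. So we can fix $N$ with
\[
 \alpha(m)>C+2H\delta\qquad\textnormal{for all middle } m.
\]

Write $p^Cw^N=\sum a_m\gamma_m$ using Proposition \ref{p:envelope}. For $x\in[x_0+\delta,x_0+2\delta]$, the sum of the high and middle terms has valuation greater than $C+\lambda_0(x-x_0)$. So the finite sum $\Sigma$ of the low terms has valuation exactly $C+\lambda_0(x-x_0)$ there. Let $m_1$ be the largest low index, and put
\[
 \Sigma'=(1-w)^{\lfloor m_1/p^s\rfloor}\Sigma.
\]
This has the same valuation as $\Sigma$ for $x>x_0$. It is an element of $A$ divided by a product of factors $p$ and $\varphi^j(\xi)$ with $j\neq s$. Hence $v_x(\Sigma')$ is concave on $I$, and so
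\[
 v_{x_0-\delta}(\Sigma')\leq C-\lambda_0\delta.
\]
On the other hand, for $m\leq m_1$ we have
\[
 \lambda(m)+p^s\big(\lfloor m_1/p^s\rfloor-\lfloor m/p^s\rfloor\big)\leq\frac{pm_1}{p-1}+2p^s\leq\lambda_0-H+2p^s.
\]
So at $x_0-\delta$ every term of $\Sigma'$ has valuation at least $-(\lambda_0-H+2p^s)\delta$. This is greater than $C-\lambda_0\delta$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mainchar}]
The class of $R[X]$ is the image of $X$ under the unit map $\bS^0(BG)\to K(R)^0(BG)$. By Equation \ref{eq:breaks} we have $\rho(R)>p^{-r}$. So the ``if'' part follows from Theorem \ref{t:small} and Proposition \ref{p:groups}.

For the converse, suppose that $R[X]$ has finite order, and that $|X^g|\neq 0$ for an element $g$ of order $p^s$ with $s\leq r$. The rank of $R[X]$ must be zero, so $s\geq 1$. We may assume that $g$ generates $G$. By Lemma \ref{l:attained} there is a map $R\to V/\pi$ with $v(\pi)=s+\frac{1}{p-1}$, and $X$ has finite order in $\TP(V/\pi)^0(BG)$.

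Rescale $c$ by $t^{-1}$, so that $L=1+\mu c$. By the Gysin sequence, this cohomology ring contains
\[
 \wh{\Delta}[[c]]\big/\big(c\,(1+L+\cdots+L^{p^s-1})\big).
\]
Here $X$ is given by $\chi(L)$ for an integer polynomial $\chi$ with $\chi(\zeta_{p^s})=|X^g|\neq 0$. So $\chi$ is prime to $\Phi_{p^s}$ over $\bQ$. It follows that $\Phi_{p^s}(L)$ divides some $p^C$ in $\wh{\Delta}[[c]]$.

Let $k=(p-1)p^{s-1}$. By Equation \ref{eq:mu} we have $\Phi_{p^s}(L)=pU+\epsilon[z]^{p^s}c^k$ with $\epsilon\in A^\times$ and $U\in 1+cA[c]$. So $p^C$ times the series
\[
 \frac{pU}{\Phi_{p^s}(L)}=\sum_{N\geq 0}w^N(-\epsilon c^k/U)^N\in\wh{\Delta}[1/p][[c]]
\]
has coefficients in the image of $\wh{\Delta}$. The coefficient of $c^{kN}$ in this series is $(-\epsilon)^Nw^N$ plus an $A$-linear combination of lower powers of $w$. By induction, every $p^Cw^N$ lies in the image of $\wh{\Delta}$. This contradicts Lemma \ref{l:boundary}.
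\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mainrate}]
Let $0<\theta<\min(1,\rho(R))$, so that $K(R)\in\cC_\theta$. By Proposition \ref{p:lens}, the composite of $\kappa$ with the unit of $\tau_{\leq m}K(R)$ has order $p^e$ with $e\leq C+(1-\theta)m/(2p-2)$. So $p^e$ times the unit extends over $C\kappa$. The obstruction to extending further over $H\bZ$ lies in $(\tau_{\leq m}K(R))^1(D)$. The $K(R)$-module $\prod_m\tau_{\leq m}K(R)$ is $ku$-nilpotent, so by Lemma \ref{l:KP} these groups are killed by a power of $p$ independent of $m$. Hence
\[
 e_m(R)\leq\frac{(1-\theta)m}{2p-2}+O(1).
\]
Letting $\theta$ increase gives the upper bound.

For the lower bound we may assume $\rho=\rho(R)<1$. Choose $R\to V/\pi$ with $v(\pi)=\nu(R)$, and let $M=K(V/\pi)^\wedge_p$ and $m=(2p-2)j$. The Hurewicz image of $\beta^{p-1}$ in $H_*(ku)$ is divisible by $p$, because $v_1$ vanishes in the $H\bF_p$-algebra $H\bF_p\sma ku$. So Lemma \ref{l:hurewicz} gives
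\[
 p^{e_m(R)}\beta^{(p-1)j}\in p^j\pi_m(M).
\]
Multiply by $t^{(p-1)j}$ in $\TP_*(V/\pi)$, and map to $\cO_x$ for $\rho/p<x<1/p$. By Equation \ref{eq:mu} we have $v_x(\mu^{p-1})=px$, so $e_m(R)+jpx\geq j$. Letting $x$ decrease to $\rho/p$ gives
\[
 e_{(2p-2)j}(R)\geq(1-\rho)j.
\]
Since $e_m(R)$ is nondecreasing in $m$, the formula for the limit follows.

Suppose (1) holds. Then $\rho(R)>1$ and $K(R)\in\cC_1$. Apply Proposition \ref{p:groups} to $X=p-[C_p]$. The free orbit acts as zero on reduced cohomology, so the reduced $K(R)$-cohomology of $BC_p$ is torsion. Hence a nonzero multiple of the unit extends over $C\kappa$, and by Lemma \ref{l:KP} a further multiple extends over $H\bZ$. This is (2).

Suppose (2) holds. We first note that $K(R)/p^e$ is always $H\bZ$-nilpotent. Indeed, if $N$ is a module over a $\theta$-small algebra then $\beta$ acts nilpotently on $N/p^e$, with cofiber an $H\bZ$-module. Now let $I$ be the fiber of $\bS\to H\bZ$. By (2), some $p^e$ kills the map $I\sma K(R)\to K(R)$, so this map factors through the $H\bZ$-nilpotent spectrum $I\sma K(R)/p^e$. It follows that $I^{\sma n}\sma K(R)\to K(R)$ is null for some $n$, which is (3).

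Suppose (3) holds. Then the reduced $K(R)$-cohomology of $BC_p$ is torsion, since this is true for $H\bZ$-modules. So $R[X]$ has finite order for $X=p-[C_p]$, and Theorem \ref{t:mainchar} forces $r=0$. This is (1).
\end{proof}

\section{Elements of large order}\label{s:exponent}
In this section $R$ is finite, and all spectra are $p$-completed. For a connective ring spectrum $B$, the cofiber sequence $\bZ_{hC_p}\to\bZ\to THH(\bF_p)$ of cyclotomic spectra gives a natural map of cofiber sequences
\[ \xymatrix@C=14pt{
 \Sigma(THH(B)\sma\bZ_{hC_p})_{hS^1}\ar[r]\ar[d] & \TC(B)\sma\bZ\ar[r]\ar[d] & \TC(B\sma\bF_p)\ar[d]\\
 \Sigma(THH(B)\sma\bZ)_{hS^1}\ar[r] & (THH(B)\sma\bZ)^{hS^1}\ar[r] & (THH(B)\sma\bZ)^{tS^1}
} \]
by \cite[Construction 2.6 and Corollaries 2.9 and 2.10]{AMMN22}. Here we have dropped the letter $H$ from Eilenberg--Mac Lane spectra.

For $B=\bS$, both spectra on the left have $\pi_{2i-1}\cong\bZ_p$. The map $\bZ_{hC_p}\to\bZ$ is $p$ times the augmentation, and the augmentation induces the map $H_{2i-2}(BS^1)\to H_{2i-2}(B(S^1/C_p))$ of degree $p^{i-1}$. So the left vertical map has degree $p^i$.

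\begin{prop}\label{p:homology}
Suppose $\nu=\nu(R)>p/(p-1)$ and $i\geq 1$. If $p^N$ kills $H_{2i-1}(\TC(R))$ then $N\geq i\big(\nu-\frac{p}{p-1}\big)$.
\end{prop}

\begin{proof}
Choose $R\to S=V/\pi$ with $v(\pi)=\nu$. The bottom row for $B=R$ maps to
\[
 \Sigma HC(S/V)\to HC^-(S/V)\to HP(S/V).
\]
The derived de Rham cohomology of $S$ over $V$ is $\Gamma=V\langle T\rangle/(T-\pi)$, where $V\langle T\rangle$ is the divided power algebra, and the Hodge filtration $F^i\Gamma$ is spanned by the $T^j/j!$ with $j\geq i$ \cite[Corollary 3.40]{Bh12}. Let $\wh{\Gamma}$ be the completion. By \cite[Theorem 1.1]{Ant19}, the boundary map $HP_{2i}(S/V)\to HC_{2i-2}(S/V)$ is the projection $\wh{\Gamma}\to\Gamma/F^i\Gamma$. Under this identification the generator of $H_{2i-2}(BS^1)$ maps to a unit in $\bZ_p$.

Let $b$ be the image, in the upper left corner for $R$, of a generator of $\pi_{2i-1}$ of the upper left corner for $\bS$. By hypothesis $p^Nb$ is the boundary of an element of $\TC_{2i}(R\sma\bF_p)$. This group is torsion. Indeed, by \cite[Theorem C]{AMMN22} it agrees up to bounded torsion with $\TC_{2i}(R_{red})$, which vanishes since $R_{red}$ is a product of finite fields. Going down the diagram, we see that $p^{N+i}$ is congruent modulo $F^i$ to a torsion element of $\wh{\Gamma}$.

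Since $\nu>\frac{1}{p-1}$, the rule $T^j/j!\mapsto\pi^j/j!$ defines a ring map $\wh{\Gamma}\to V$. It kills torsion, and it takes $F^i$ to elements of valuation at least $i(\nu-\frac{1}{p-1})$. Hence $N+i\geq i(\nu-\frac{1}{p-1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mainexp}]
Suppose $p^N$ kills the finite group $K_{2i-1}(R)$. By Lemma \ref{l:hurewicz}, $p^{N+e_{2i-1}(R)+1}$ kills $H_{2i-1}(K(R))$. The cofiber of the trace $K(R)\to\TC(R)$ is an Eilenberg--Mac Lane spectrum in degree $-1$ \cite{HeMa97}, so its homology in positive degrees is killed by $p$. Proposition \ref{p:homology} and Theorem \ref{t:mainrate} now give
\[
 N\geq i\Big(\nu-\frac{p}{p-1}\Big)-e_{2i-1}(R)-2=i\Big(\nu-\frac{p}{p-1}-\frac{1-\rho}{p-1}\Big)-o(i).
\]
The coefficient of $i$ is $\omega(R)$, and it remains to see that it is positive. If $1/p\leq\rho<1$ then Equation \ref{eq:rho} reads $\nu=1+\frac{1}{(p-1)\rho}$, so
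\[
 \omega(R)=\frac{(1-\rho)^2}{(p-1)\rho}>0.
\]
If $\rho<1/p$ then $\nu-\frac{p}{p-1}>1$ by Equation \ref{eq:breaks}, and again $\omega(R)>0$.
\end{proof}

\end{document}
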